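\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\YY}{\mathcal Y}
\newcommand{\g}{\mathbf g}
\newcommand{\Lb}{\underline L}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\chib}{\underline\chi}
\newcommand{\chih}{\widehat\chi}
\newcommand{\chibh}{\widehat{\underline\chi}}
\newcommand{\trc}{\tr\chi}
\newcommand{\trb}{\tr\chib}
\newcommand{\etab}{\underline\eta}
\newcommand{\betab}{\underline\beta}
\newcommand{\bbc}{\check{\underline\beta}}
\newcommand{\rc}{\check\rho}
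\newcommand{\rcb}{\overline{\check\rho}}
\newcommand{\Ups}{\Upsilon}
\newcommand{\nab}{\nabla}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\lep}{\lessapprox}
\newcommand{\ep}{\varepsilon}
\newcommand{\dual}{{}^\star}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{curl}

\begin{document}

\title[The canonical foliation with large curvature flux]{The canonical foliation on null hypersurfaces\\ with large curvature flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\HH$ be a smooth null hypersurface of finite affine length issuing from a spacelike $2$-sphere $S$ in a vacuum spacetime. We prove that the canonical foliation of $\HH$ never breaks down in the interior: it continues until one of its leaves touches the future boundary. Up to that leaf, its geometry is controlled by the length of $\HH$, the geometry of $S$, the $L^2$ curvature flux, a lower bound for $\trc$ and the $L^2$ norms of the torsion along the generators. In particular both null expansions are uniformly bounded. None of these quantities has to be small, which removes the smallness assumption from a theorem of Czimek and Graf. We also show that on a complete Schwarzschild cone the canonical foliation can fail to exhaust the cone.
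\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Einstein vacuum equations and curvature in $L^2$}
Let $(\mathcal M,\g)$ be a smooth Lorentzian $4$-manifold with $\mathbf{Ric}=0$. The bounded $L^2$ curvature theorem \cite{KRS} controls such spacetimes locally from the $L^2$ norm of the curvature on a spacelike hypersurface. Czimek and Graf \cite{CG2} obtained a version in which part of the data lies on a null hypersurface. It requires a foliation of that hypersurface whose two null expansions are bounded, and they provided one in \cite{CG} for data close to Minkowski space. Gravitational collapse, which motivates these results, involves data far from Minkowski space. This paper studies the same foliation for data of any size.

\subsection{Null hypersurfaces and the canonical foliation}
Let $\HH$ be a null hypersurface issuing from a spacelike $2$-sphere $S$. Fix a geodesic generator $L$, with affine parameter $s$ equal to $1$ on $S$. The level sets of $s$ form the \emph{geodesic foliation}, whose quantities carry a prime. A general foliation $(S_v)$ with $S_1=S$ has a \emph{null lapse} $\Omega=Lv$, null second fundamental forms $\chi,\chib$, a torsion $\zeta$ and null curvature components $R=(\alpha,\beta,\rho,\sigma,\betab)$; see Section~\ref{sec:setup}. The \emph{curvature flux} is $\norm{R'}_{L^2(\HH)}$. We put $\rc=\rho-\frac12\chih\cdot\chibh$, and a bar denotes the mean over $S_v$.

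\begin{definition}[Canonical foliation, \cite{KN,N,CG}]\label{def:can}
The foliation $(S_v)$ is \emph{canonical} if on each leaf
\[
\Delta\log\Omega=-\Div\zeta+\rc-\rcb,\qquad \overline{\log\Omega}=0 .
\]
\end{definition}

\subsection{Earlier results}
Klainerman and Rodnianski \cite{KR,KRtrace} controlled the geodesic foliation by a small curvature flux. Shao \cite{Shao} simplified the underlying calculus, and Alexakis and Shao \cite{AS} treated complete cones close to Schwarzschild. These results give no uniform bound for $\trb'$. The canonical foliation was introduced in \cite{KN,N} because its $\trb$ is more regular. At the level of the curvature flux the following is known.

\begin{theorem}[Czimek--Graf \cite{CG}, rough version]\label{thm:CG}
Let the geodesic foliation be smooth for $1\le s\le5/2$. If the curvature flux, and the deviations from Minkowski space of the data on $S$ and of $\chi',\zeta'$ on $\HH$, are sufficiently small, then the canonical foliation exists for $1\le v\le2$. Its expansions are bounded and its connection coefficients have one derivative in $L^2(\HH)$.
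\end{theorem}

With more regularity, the canonical foliation has been constructed for large data on a short piece of a cone \cite{LZ}, and near a vertex \cite{Graf}. For the related constant mass aspect function foliation \cite{Sauter}, Le \cite{Le} proved global existence near Schwarzschild. We know of no earlier long-time result for the canonical foliation with large data, even in the smooth category.

\subsection{First version of the main results}
The precise form of the next statement is Theorem~\ref{thm:main}.

\begin{theorem}[Existence and control for large data, version 1]\label{thm:rough}
Let $\HH=\{1\le s\le s_*\}$ be any smooth null hypersurface issuing from $S$, with $1<s_*<\infty$.
\begin{enumerate}
\item \textbf{Existence.} The canonical foliation exists, and is smooth and unique, up to a first leaf that touches $\{s=s_*\}$.
\item \textbf{$L^2$-regularity.} Up to this leaf, the norms
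\[
\norm{(\log\Omega,\trc,\trb)}_{L^\infty},\qquad \norm{R}_{L^2},\qquad \norm{(\nab,\nab_L)(\chi,\chib,\zeta,\nab\log\Omega)}_{L^2}
\]
are bounded in terms of $s_*$, low regularity norms on $S$, the curvature flux, $\inf_\HH\trc$, and the supremum over the generators of $\int|\zeta'|^2ds$.
\end{enumerate}
\end{theorem}

One would next like the leaves to sweep out all of $\HH$ when $\HH$ is complete. This is false.

\begin{theorem}[Failure of exhaustion]\label{thm:schw}
Consider an outgoing spherically symmetric null cone in the Schwarzschild exterior of mass $m>0$, with $L=\pr_r$ and polar angle $\vartheta$. It has a smooth section $S$, with $r\le4m$ where $\vartheta\ge\pi/3$, with the following property. The maximal canonical foliation starting from $S$ reaches arbitrarily large $r$ on the generator $\vartheta=0$, but none of its leaves meets $\{\vartheta\ge\pi/3,\ r\ge11m\}$.
\end{theorem}

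\noindent\textbf{Remarks.}
\begin{enumerate}
\item Theorem~\ref{thm:rough} assumes no smallness, no closeness of $S$ to a round sphere and no Besov norm on $S$.
\item The starting point is a sign. In the canonical foliation $L\trb+\frac12\trc\,\trb=2\rcb+2|\etab|^2$, and by Gauss--Bonnet $\rcb$ is controlled by $\norm{\trb}_{L^1(S_v)}$. Moreover $\trb$ is essentially the Laplacian of the bounded function $s|_{S_v}$, so its negative part controls its $L^1$ norm. This gives a \emph{linear} Gr\"onwall inequality (Lemma~\ref{lem:energy}).
\item The resulting bound is critical. We improve it by a Campanato iteration with weight $\Omega^{-1}$, followed by a logarithmic argument in the spirit of Yudovich and Brezis--Gallou\"et (Lemma~\ref{lem:morrey}).
\item Several ideas are borrowed. The use of parallel frames follows \cite{Shao}. The renormalised Bianchi equations and the potentials $\phi,\psi$ of Section~\ref{sec:Ups} follow \cite{KR,CG}. Lemma~\ref{lem:trace} adapts to rough coefficients the integration by parts proof of the flat trace estimate mentioned in \cite{KRtrace}. No geometric Littlewood--Paley theory is needed.
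\end{enumerate}

\section{Geometric setup and main results}\label{sec:setup}

\subsection{Foliations on null hypersurfaces}
The flow of $L$ identifies $\HH$ with $[1,s_*]\times S$. We describe a foliation by graphs $S_v=\{s=f(v,x)\}$, with $f(1,\cdot)=1$ and $\pr_vf>0$, and set
\[
u:=\log\pr_vf=-\log\Omega,\qquad \Ups:=\nab f .
\]
Thus $\pr_v=e^uL$, and $ds=e^udv$ along each generator. Let $g$, $\epsilon$, $\nab$, $K$ be the metric, area form, connection and Gauss curvature of $S_v$, and let $\dual\xi_A=\epsilon_{AB}\xi_B$. Let $\nab_L$ be the projection of $\mathbf D_L$ to the leaves. Tensors tangent to different foliations are compared by viewing them on $T\HH/\mathbb RL$.

Let $\Lb$ be the null normal of $S_v$ with $\g(L,\Lb)=-2$, and let $e_1,e_2$ be an oriented orthonormal frame of $S_v$. As in \cite{CG},
\begin{gather*}
\chi_{AB}=\g(\mathbf D_AL,e_B),\quad \chib_{AB}=\g(\mathbf D_A\Lb,e_B),\quad \zeta_A=\tfrac12\g(\mathbf D_AL,\Lb),\quad \etab_A=\tfrac12\g(\mathbf D_L\Lb,e_A),\\
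\alpha_{AB}=\mathbf R_{ALBL},\quad \beta_A=\tfrac12\mathbf R_{AL\Lb L},\quad \rho=\tfrac14\mathbf R_{\Lb L\Lb L},\quad \sigma=\tfrac14\dual\mathbf R_{\Lb L\Lb L},\quad \betab_A=\tfrac12\mathbf R_{A\Lb\,\Lb L}.
\end{gather*}
Hats denote tracefree parts. We also use
\[
\check\sigma=\sigma-\tfrac12\chih\wedge\chibh,\qquad \bbc=\betab+2\chibh\cdot\zeta,\qquad \mu=-\rc-\Div\zeta,\qquad \DD_1^\star(\phi,\psi)=-\nab\phi+\dual\nab\psi .
\]

\subsection{Null structure and Bianchi equations}
We write $F*G$ for a sum of contractions with universal coefficients. In every foliation the following equations hold; see \cite{CK} and \cite[Section 2]{CG}.
\begin{gather}
\mathcal L_Lg=2\chi,\qquad \nab_L\chi=-\chi\cdot\chi-\alpha,\qquad L\trc=-|\chi|^2,\label{eq:chi}\\
\etab=\nab u-\zeta,\qquad \nab_L\zeta=-\beta-\chi\cdot(\zeta-\etab),\label{eq:zeta}\\
\nab_L\chib=2\nab\etab+\rho g+\sigma\epsilon+\chi*\chib+\etab*\etab,\label{eq:chib}\\
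L\trb+\tfrac12\trc\,\trb=2\Div\etab+2\rc+2|\etab|^2,\label{eq:trb0}\\
K=-\tfrac14\trc\,\trb-\rc,\qquad \Curl\zeta=-\Curl\etab=\check\sigma,\label{eq:gauss}\\
\Div\chih=\tfrac12\nab\trc-\beta+\zeta*\chi,\qquad \Div\chibh=\tfrac12\nab\trb+\betab+\zeta*\chib,\label{eq:cod}\\
L\rc+\tfrac32\trc\,\rc=\Div\beta+(\zeta,\etab)*\beta+\chi*(\nab\etab,\chi*\chib,\etab*\etab),\label{eq:rho}\\
\nab_L\bbc+\trc\,\bbc=\DD_1^\star(\rho,\sigma)+(\zeta,\etab)*(R,\nab\etab,\chi*\chib,\etab*\etab).\label{eq:bb}
\end{gather}
For a scalar $\phi$,
\begin{equation}\label{eq:comm}
\nab_L\nab\phi=\nab L\phi+(L\phi)\nab u-\chi\cdot\nab\phi .
\end{equation}
The foliation is canonical exactly when
\begin{equation}\label{eq:can}
\Div\etab=-\rc+\rcb,\qquad \overline u=0 ,
\end{equation}
and in that case \eqref{eq:trb0} becomes
\begin{equation}\label{eq:trb}
L\trb+\tfrac12\trc\,\trb=2\rcb+2|\etab|^2 .
\end{equation}

\subsection{Comparison of foliations}
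The objects $g$, $\chi$, $\alpha$, $\nab_L$ do not depend on the foliation. From $e_A=e'_A+\Ups_AL$ and $\Lb=\Lb'+2\Ups_Ae'_A+|\Ups|^2L$ one obtains (see \cite[Section 2]{CG})
\begin{gather}
\zeta=\zeta'+\chi\cdot\Ups,\qquad \etab'=-\zeta',\qquad \nab_L\Ups=\etab+\zeta',\qquad |R|\le C(1+|\Ups|)^3|R'|,\label{eq:cmp1}\\
\chib=\chib'+2\nab\Ups-2\zeta'\otimes\Ups-2\Ups\otimes\zeta'-|\Ups|^2\chi,\label{eq:cmp2}\\
\nab F=\nab'F+\Ups\otimes\nab_LF+\chi*\Ups*F.\label{eq:cmp3}
\end{gather}
The last term of \eqref{eq:cmp3} is absent for scalars.

\subsection{Weak regularity and norms}
Let $D_r(x)\subset\mathbb R^2$ be the disc of radius $r$ about $x$. The following is a variant of the notion in \cite{Shao,CG}. For spheres of bounded area it follows from theirs by subdividing the charts.

\begin{definition}\label{def:weak}
A Riemannian sphere is \emph{weakly regular with constant $\Lambda$} if it has at most $\Lambda$ oriented charts onto $D_3(0)$ such that the discs $D_1(0)$ cover it and, in each chart,
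\[
\Lambda^{-1}\delta_{ij}\le g_{ij}\le\Lambda\delta_{ij},\qquad \norm{\pr g_{ij}}_{L^2}\le\Lambda .
\]
\end{definition}

Such a sphere carries a Lipschitz partition of unity supported in the discs $D_2(0)$, and the scalar Sobolev and Poincar\'e inequalities hold on it, with constants depending on $\Lambda$. We transport the charts of $S$ along $L$. The symbol $\pr$ denotes derivatives in $x$ along the leaves. A \emph{disc} $D_r$ means $D_r(x)$ in one of the charts, with $x\in D_2(0)$ and $r\le1$.

In $L^p_xL^q_v$ the norm along the generators is taken first, and $L^q_vL^p_x$ is the opposite order. Norms without a domain are taken over the foliated region, and $(I)$ restricts the parameter to an interval $I$. Put
\[
\NN_1(F):=\norm F_{L^2}+\norm{\nab F}_{L^2}+\norm{\nab_LF}_{L^2}.
\]
For the data on $S$ and for the canonical foliation we use
\begin{align*}
\mathcal I'&:=\norm{(\trc,\trb')}_{L^\infty(S)}+\norm{(\nab'\trc,\nab'\trb',\chibh',\mu')}_{L^2(S)},\\
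\mathcal O&:=\norm{(\log\Omega,\Ups,\trc,\trb)}_{L^\infty}+\NN_1(\chi,\chib,\zeta,\etab,\nab\log\Omega)+\norm{L\log\Omega}_{L^2_vL^4_x}\\
&\qquad+\norm{(\chi,\zeta,\etab,\nab\log\Omega)}_{L^\infty_xL^2_v}+\norm{(\nab\trc,\nab\trb,\mu)}_{L^2_xL^\infty_v}.
\end{align*}

\subsection{Main result}

\begin{theorem}[Existence and control for large data, version 2]\label{thm:main}
Let $1<s_*<\infty$ and $\Lambda\ge1$. Let $\HH\simeq[1,s_*]\times S$ be a smooth null hypersurface in a vacuum spacetime. Assume that $S$ is weakly regular with constant $\Lambda$, that
\begin{equation}\label{eq:H1}
\mathcal I'\le\Lambda,\qquad \norm{R'}_{L^2(\HH)}\le\Lambda,
\end{equation}
and that on $\HH$
\begin{equation}\label{eq:H2}
\trc\ge-\Lambda,\qquad \norm{\zeta'}_{L^\infty_xL^2_s}\le\Lambda .
\end{equation}
Then the following holds with a constant $C=C(\Lambda,s_*)$.
\begin{enumerate}
\item \textbf{Existence and smoothness.} There is a unique smooth canonical foliation $(S_v)_{1\le v\le v_*}$ with $S_1=S$ and $\max_{S_{v_*}}s=s_*$. Moreover $C^{-1}\le v_*-1\le C$.
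\item \textbf{$L^2$-regularity.} Its leaves are weakly regular with constant $C$, and $\mathcal O+\norm R_{L^2}\le C$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item Every smooth compact $\HH$ satisfies the hypotheses for some $\Lambda$. Hence Theorem~\ref{thm:rough} follows.
\item The smallness hypothesis of the precise theorem in \cite{CG} contains both \eqref{eq:H1} and \eqref{eq:H2}. It also contains Besov norms on $S$ and the $\NN_1$ norms of $\chi'$ and $\zeta'$, which we do not assume. For small data, \cite{CG} bounds the deviation from Minkowski space linearly. We do not rederive that bound.
\item The flux bound and \eqref{eq:H2} are necessary on the foliated region. They follow from the conclusion by inverting \eqref{eq:cmp1}.
\item For small data, \eqref{eq:H2} follows from the flux bound and Besov bounds on $S$ \cite{KR}. We do not know whether the second bound in \eqref{eq:H2} can be derived in this way for large data.
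\item In the example of Theorem~\ref{thm:schw} one $\Lambda$ serves for all $s_*$, since $\trc>0$, $|\zeta'|=O(r^{-2})$ and $|R'|=O(r^{-3})$. So the bound for $\log\Omega$ must depend on $s_*$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:main} and organisation of the paper}
From now on $\les$ and $\simeq$ hide constants depending on $\Lambda$, $s_*$ and any displayed subscripts. The proof has three steps.

\smallskip\noindent\textbf{Step 1.} \emph{The lapse is bounded a priori.} This is proved in Sections~\ref{sec:geo}--\ref{sec:lapse}.

\begin{proposition}\label{prop:apriori}
Let $(S_v)_{1\le v\le\bar v}$ be a smooth canonical foliation contained in $\HH$. Then $\bar v\les1$, $|u|\les1$, and the leaves are weakly regular with a constant $\les1$. On every leaf and every disc,
\[
\fint_{D_r}\big(|\trb|+|\Ups|^2\big)\les r^{-1/2}.
\]
\end{proposition}

\noindent\textbf{Step 2.} \emph{The foliation reaches the boundary.} Section~\ref{sec:exist} deduces this from Step 1. Since $|u|\les1$, it follows that $v_*-1\simeq1$.

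\smallskip\noindent\textbf{Step 3.} \emph{The bound $\mathcal O+\norm R_{L^2}\les1$ holds on $[1,v_*]$.} This is proved in Sections~\ref{sec:L2}--\ref{sec:trace}.

\smallskip
Section~\ref{sec:calc} collects the analytic tools, two of which are proved in Appendix~\ref{app}. Theorem~\ref{thm:schw} is proved in Section~\ref{sec:schw}.

\section{Calculus prerequisites}\label{sec:calc}

\subsection{Sobolev inequalities and Hodge systems}
In this subsection the metrics of the leaves are uniformly equivalent to that of $S$. In each chart we are given an oriented orthonormal frame, with connection form $\omega=g(\nab e_1,e_2)$. In global estimates $|\omega|$ is summed over the charts.

\begin{lemma}\label{lem:sob}
If $|u|\les1$ and the parameter interval has length $\simeq1$, then
\[
\norm F_{L^4_xL^\infty_v}^2\les\big(\norm F_{L^2}+\norm{\nab F}_{L^2}\big)\big(\norm F_{L^2}+\norm{\nab_LF}_{L^2}\big).
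\]
\end{lemma}
\begin{proof}
Integration along the generators gives $\norm F^4_{L^4_xL^\infty_v}\les\norm F_{L^6}^3(\norm F_{L^2}+\norm{\nab_LF}_{L^2})$. The Gagliardo--Nirenberg inequality for $|F|$ on each leaf gives $\norm F_{L^6}^3\les\norm F^2_{L^4_xL^\infty_v}(\norm F_{L^2}+\norm{\nab F}_{L^2})$.
\end{proof}

\begin{lemma}[Hodge systems]\label{lem:hodge}
Let $\DD$ be $(\Div,\Curl)$ on $1$-forms, $\Div$ on symmetric tracefree tensors, or $\DD_1^\star$ on pairs of functions. There is $q_0\in[12/7,2)$, depending on $\Lambda$ and $s_*$, such that for $q\in\{q_0,2\}$ and every interval $I$,
\[
\norm{\nab F}_{L^q_xL^2_v(I)}\les\norm{\DD F}_{L^q_xL^2_v(I)}+\norm{(1+|\omega|)F}_{L^q_xL^2_v(I)} .
\]
For pairs of functions the term with $\omega$ is absent.
\end{lemma}
\begin{proof}
This is the classical argument for the Beltrami equation \cite{AIM}. Combine the two frame components of $F$ into a complex function $\mathsf F$. Up to signs and conjugation, $\DD F=(e_1+ie_2)\mathsf F+\omega*F$. We have $e_1+ie_2=a(\pr_{\bar z}-\nu\pr_z)$ with $|a|\simeq1$ and $|\nu|\le\nu_0<1$. The Beurling transform maps $\pr_{\bar z}\mathsf F$ to $\pr_z\mathsf F$ when $\mathsf F$ has compact support. It is an isometry of $L^2_xL^2_v$ and is bounded on $L^p_xL^2_v$ for $1<p<\infty$. By interpolation its norm is less than $1/\nu_0$ for $p$ near $2$, so the term with $\nu$ is absorbed. Apply this to $\mathsf F$ multiplied by the partition of unity.
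\end{proof}

\subsection{Morrey spaces}
We use four standard facts in the plane. Write $w_r$ for the mean of $w$ on a disc $D_r$ with fixed centre.
\begin{itemize}
\item[(M1)] For $r\le t$ we have $|w_r-w_t|^2\le C\log(2t/r)\norm{\pr w}^2_{L^2(D_t)}$. Hence $\fint_{D_r}w^2\le C\log(2/r)\norm w_{H^1(D_1)}^2$. Also $\fint_{D_r}e^{3|w-w_r|}$ is bounded in terms of $\norm{\pr w}_{L^2(D_r)}$, by Trudinger's inequality.
\item[(M2)] If $\fint_{D_r}|\pr w|^2\le M^2r^{-1/2}$ on all discs, then the interior $C^{3/4}$ seminorm of $w$ is at most $CM$.
\item[(M3)] If $\fint_{D_r}|h|\le Mr^{-1/2}$ on all discs, then $h=\pr_iH^i$ in the interior, with $\norm H_{C^{1/2}}\le CM$. Here $H$ is the gradient of the Newtonian potential.
\item[(M4)] Let $A$ be measurable, bounded and uniformly elliptic. Suppose that $\pr_i(A^{ij}\pr_jw)=\pr_iX^i$ and $\int_{D_r}|X|^2\le Mr^{3/4}$ on all discs. Then $w$ has an interior H\"older bound depending only on $M$, the ellipticity and $\norm w_{H^1}$ \cite[Section 5.4]{Morrey}.
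\end{itemize}

The next lemma will be applied before any pointwise bound for the lapse is known.

\begin{lemma}[Weighted decay]\label{lem:decay}
Let $u$ be a smooth solution of $\pr_i(A^{ij}\pr_ju)=\pr_iX^i+h$ on $D_1$, where $A$ is symmetric and
\[
M^{-1}\le A\le M,\qquad \norm{\pr A}_{L^2}+\norm{\pr u}_{L^2}+\norm h_{L^1}\le M .
\]
On concentric discs set
\[
\mathsf E(r)=\fint_{D_r}e^u|\pr u|^2,\qquad \mathsf Z(r)=\fint_{D_r}\big(e^u|X|^2+(e^u+e^{u_r})|h|\big).
\]
Then for $\ep>0$ and $r\le1$,
\[
\mathsf E(r)\le C(M,\ep)\Big(r^{-\ep}\mathsf E(1)+\sum_{r\le t\le1,\ t\ \mathrm{dyadic}}(t/r)^\ep\,\mathsf Z(t)\Big).
\]
\end{lemma}

\subsection{Trace estimate}
\begin{lemma}\label{lem:trace}
Let $I\subset J$ be compact intervals with $M^{-1}\le|J|\le M$. Let smooth functions on $J\times\overline{D_2(0)}$ satisfy $\pr_iF=a_i^A\pr_vP_A+E_i$, with $|a|\le M$. Then for $x_0\in D_1(0)$,
\begin{align*}
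C(M)^{-1}\int_IF(v,x_0)^2dv\le{}&\norm F_{H^1}\big(\norm F_{H^1}+\norm E_{L^3_xL^2_v}\big)+\big(\norm F_{H^1}+\norm{F\pr a}_{L^2}\big)\norm{\pr_vP}_{L^2}\\
&+\big(\norm F_{H^1}+\norm{F\pr_va}_{L^2}\big)\norm{\pr P}_{L^2(I)} .
\end{align*}
All norms except the last are taken on $J\times D_2(0)$.
\end{lemma}

\section{Low regularity estimates}

Several estimates below are first proved on an interval $I$, with a factor $|I|^{1/2}$ in front of the term to be absorbed. We then absorb that term for $|I|$ below a fixed constant, and iterate over $O(1)$ consecutive intervals. We call this \emph{subdivision}.

\subsection{Bounds for the geodesic foliation}\label{sec:geo}
By \eqref{eq:chi}, $\trc$ is nonincreasing along the generators. So \eqref{eq:H1} and \eqref{eq:H2} give
\begin{equation}\label{eq:chibd}
|\trc|\le\Lambda,\qquad \int_1^{s_*}|\chi|^2ds\le2\Lambda .
\end{equation}
Hence the metrics of all graphs over $S$ are uniformly equivalent. Also, if $|\nab_LF|\les|\chi||F|+|W|$, then along a generator $\sup|F|$ is bounded by a constant times $\int|W|ds$ plus the value of $|F|$ at any one point. We use both facts without comment.

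Set $n:=K-\Div\zeta=\mu-\frac14\trc\,\trb$.

\begin{lemma}[Frames]\label{lem:frames}
Each chart has an oriented orthonormal frame with $\nab_Le_A=0$, and a function $b(x)\ge1$ with $\norm b_{L^p}\les_p1$ for all $p<\infty$, such that in every foliation
\begin{gather}
K=-\Div\dual\omega,\qquad \omega=\omega'+\chi*\Ups,\qquad |\omega|+|\zeta|\les b+|\zeta'|+|\chi||\Ups|,\label{eq:om}\\
|n(v_1,x)|\les|n(v_0,x)|+\int_{v_0}^{v_1}\big|\nab\big(e^u\chi*(\zeta,\etab)\big)\big|\,dv\qquad(v_0\le v_1).\label{eq:n}
\end{gather}
\end{lemma}
\begin{proof}
Take any frame with $\nab_Le_A=0$. The first identity is $d\omega=-K\epsilon$, and the second follows from $e_A=e'_A+\Ups_AL$. In particular $d(\omega-\dual\zeta)=-n\epsilon$. Since $\pr_vg=2e^u\chi$, the variation formula for the Levi-Civita connection and \eqref{eq:cod} give
\[
\pr_v\omega=\dual\big(\Div(e^u\chi)-\nab(e^u\trc)\big)=e^u\big(-\dual\beta+\chi*(\zeta,\etab)\big).
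\]
By \eqref{eq:zeta}, $\pr_v\dual\zeta$ has the same form. Therefore
\begin{equation}\label{eq:omz}
\pr_v(\omega-\dual\zeta)=e^u\chi*(\zeta,\etab).
\end{equation}
Taking the exterior derivative gives \eqref{eq:n}.

On $S$ we have $\norm n_{L^2}\les1$. The Newtonian potential in the chart gives a $1$-form $\xi$ with $d\xi=-n\epsilon$ and $\norm\xi_{L^p}\les_p1$. The form $\omega-\dual\zeta-\xi$ is closed on the disc, so a rotation of the frame on $S$ makes it vanish. Now integrate \eqref{eq:omz} in the geodesic foliation. By \eqref{eq:H2} and \eqref{eq:chibd}, $|\omega'-\dual\zeta'|\les1+|\xi|=:b$.
\end{proof}

We fix these frames and write $\theta^A_i$ for the coordinate components of the coframe.

\begin{lemma}\label{lem:geo}
In the geodesic foliation,
\[
\NN_1(\chi,\zeta')+\norm{(\chi,\zeta')}_{L^4_xL^\infty_s}+\norm{(\nab'\trc,\chib',\pr\theta)}_{L^2_xL^\infty_s}\les1 .
\]
\end{lemma}
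\begin{proof}
On each generator, $|\chi|+|\zeta'|\les1$ at some point. So \eqref{eq:chi}, \eqref{eq:zeta} and \eqref{eq:om} bound $\chi,\zeta',\omega'$ in $L^2_xL^\infty_s$. The product of one of these with $\chi$ or $\zeta'$ is then bounded in $L^2$. In particular $\nab_L\chi$, $\nab_L\zeta'$ and the lower order terms of Lemma~\ref{lem:hodge} are bounded in $L^2$.

Let $I=[s_0,s_1]$. Differentiating $L\trc=-|\chi|^2$, and applying Lemma~\ref{lem:hodge} to \eqref{eq:cod}, we get
\begin{align*}
\norm{\nab'\trc}_{L^2_xL^\infty_s(I)}&\les\norm{\nab'\trc}_{L^2(S'_{s_0})}+\norm{\nab'\chi}_{L^2(I)},\\
\norm{\nab'\chi}_{L^2(I)}&\les1+|I|^{1/2}\norm{\nab'\trc}_{L^2_xL^\infty_s(I)} .
\end{align*}
Subdivision bounds both norms.

By \eqref{eq:gauss}, $|\Div'\zeta'|+|\Curl'\zeta'|\les|n'|+|R'|+|\chi||\chib'|$. Together with \eqref{eq:n} and \eqref{eq:chib} this gives
\begin{align*}
\norm{n'}_{L^2_xL^\infty_s(I)}&\les1+\norm{n'}_{L^2(S'_{s_0})}+\norm{\nab'\zeta'}_{L^2(I)},\\
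\norm{\chib'}_{L^2_xL^\infty_s(I)}&\les1+\norm{\chib'}_{L^2(S'_{s_0})}+|I|^{1/2}\norm{\nab'\zeta'}_{L^2(I)},\\
\norm{\nab'\zeta'}_{L^2(I)}&\les1+|I|^{1/2}\norm{n'}_{L^2_xL^\infty_s(I)}+\norm{\chib'}_{L^2_xL^\infty_s(I)} .
\end{align*}
Subdivision bounds these three norms, and Lemma~\ref{lem:sob} gives the $L^4_xL^\infty_s$ bounds.

Finally, $\pr_s\theta^A_i=\chi_{AB}\theta^B_i$. We have $|\pr\chi_{AB}|\les|\nab'\chi|+|\omega'||\chi|$ on $\HH$ and $|\pr\theta|\les|\pr g|+|\omega'|$ on $S$. Differentiating in $x$ and integrating in $s$ bounds $\pr\theta$.
\end{proof}

In particular the function
\[
B(x):=1+\sup_s\big(|\chib'|+|\zeta'|^2+|\nab'\trc|\big)\qquad\text{satisfies}\qquad\norm B_{L^2(S)}\les1 .
\]

\subsection{The $L^1$ bound for $\trb$}\label{sec:energy}
Let $(S_v)_{1\le v\le\bar v}$ be as in Proposition~\ref{prop:apriori}. Define the function
\[
Y(v,x):=\int_1^v|\etab|^2e^u\,dv',
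\]
which is nondecreasing in $v$. Taking the trace of \eqref{eq:cmp2} and integrating by parts, we have for Lipschitz $\Psi$
\[
\int_{S_v}\Psi\,\trb=\int_{S_v}\Psi\big(\trb'-4\zeta'\cdot\Ups-\trc\,|\Ups|^2\big)-2\nab\Psi\cdot\Ups .
\]
Let $\varphi\ge0$. First take $\Psi=\varphi e^{\lambda f}$ with $\lambda=1+\Lambda/2$, so that $2\lambda+\trc\ge2$. Then take $\Psi=\varphi\,\trc$ and use $\nab\trc=\nab'\trc-|\chi|^2\Ups$. Since $1\le f\le s_*$, we obtain
\begin{align}
\int_{S_v}\varphi e^{\lambda f}\big(\trb+|\Ups|^2\big)&\le C\int_{S_v}\varphi B+|\nab\varphi||\Ups|,\label{eq:ibp1}\\
\int_{S_v}\varphi|\chi|^2|\Ups|^2&\les\int_{S_v}\varphi\big(|\trb|+|\Ups|^2+B+B|\Ups|\big)+|\nab\varphi||\Ups| .\label{eq:ibp2}
\end{align}

\begin{lemma}\label{lem:energy}
We have $|\rcb|\les1$, $\norm{Y(\bar v)}_{L^1(S)}\les1$, and pointwise
\begin{equation}\label{eq:Ypt}
\trb\ge-C,\qquad |\trb|+|\Ups|^2\les1+Y .
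\end{equation}
\end{lemma}
\begin{proof}
Let $N(v)$ be the $L^1(S)$ norm of the negative part of $\trb(v,\cdot)$. By \eqref{eq:ibp1} with $\varphi=1$, $\norm{\trb}_{L^1(S_v)}\les1+N(v)$. By \eqref{eq:gauss} and Gauss--Bonnet,
\[
|S_v|\,\rcb=-4\pi-\tfrac14\int_{S_v}\trc\,\trb,\qquad\text{so}\qquad|\rcb|\les1+N .
\]
With $\varpi=\exp(\frac12\int_1^s\trc)\simeq1$, equation \eqref{eq:trb} integrates to
\begin{equation}\label{eq:trbint}
\varpi\,\trb=\trb|_S+2\int_1^v\varpi\big(\rcb+|\etab|^2\big)\pr_vf\,dv' .
\end{equation}
Discard $|\etab|^2$ and integrate over $S$. With $\mathcal V(v)=\int_Sf(v,\cdot)$ we find
\[
N(v)\les1+\int_1^v(1+N)\,d\mathcal V .
\]
The function $\mathcal V$ is increasing and $\mathcal V\les1$, so Gr\"onwall's lemma gives $N\les1$. Hence $|\rcb|+\norm{\trb}_{L^1(S_v)}\les1$.

As $\int\pr_vf\,dv\le s_*$, \eqref{eq:trbint} now yields $C^{-1}Y-C\le\trb\le CY+C$. This gives the claims for $Y$ and $\trb$. The claim for $\Ups$ follows by integrating $\nab_L\Ups=\etab+\zeta'$.
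\end{proof}

By \eqref{eq:can}, \eqref{eq:zeta}, \eqref{eq:gauss} and \eqref{eq:om}, in each chart
\begin{equation}\label{eq:u}
\Delta u=\Div(\zeta-\dual\omega)+\tfrac14\trc\,\trb+\rcb .
\end{equation}
In coordinates this reads $\pr_i(A^{ij}\pr_ju)=\pr_iX^i+h$, where
\begin{equation}\label{eq:Xh}
A^{ij}=\sqrt{\det g}\,g^{ij},\qquad |X|\les b+|\zeta'|+|\chi||\Ups|,\qquad |h|\les1+Y .
\end{equation}

\begin{lemma}\label{lem:H1}
On every leaf, $\norm u_{H^1}+\norm{\etab}_{L^2}+\norm{\pr\theta}_{L^2}\les1$. Moreover
\begin{equation}\label{eq:budget}
\bar v\les1,\qquad \int_1^{\bar v}\norm{e^{u/2}}^2_{H^1(S_v)}dv\les1 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:ibp2} with $\varphi=1$ and Lemma~\ref{lem:energy}, $|\chi||\Ups|$ is bounded in $L^2(S_v)$. Hence so are $\zeta$ and $\omega$. So is $\pr\theta$, which differs from its geodesic counterpart by $O(|\chi||\Ups|)$.

We have $|\trb|\les e^{\lambda f}(\trb+C)$. Thus \eqref{eq:ibp1} with $\varphi=|u|$ gives $\int_{S_v}|u||\trb|\les\norm u_{H^1}$. Testing \eqref{eq:u} with $u$ times the partition of unity, we get $\norm{\nab u}_{L^2}^2\les\norm u_{H^1}$. Since $\overline u=0$, this bounds $u$ in $H^1$, and then $\etab=\nab u-\zeta$ in $L^2$.

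Along a generator, $\int e^udv\le s_*$ and
\[
\int|\nab u|^2e^udv\les Y(\bar v)+\int\big(|\zeta'|^2+|\chi|^2|\Ups|^2\big)ds\les1+Y(\bar v).
\]
Integration over $S$ gives the second bound in \eqref{eq:budget}. The first follows from it, because $\overline{e^u}\ge1$ by Jensen's inequality.
\end{proof}

\subsection{Bounds for the lapse}\label{sec:lapse}

\begin{lemma}\label{lem:morrey}
For $0<\ep\le\frac12$ and every disc, $\fint_{D_r}Y(\bar v)\les_\ep r^{-\ep}$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $\ep$. Let $y(v)=1+\sup r^\ep\fint_{D_r}Y(v)$, the supremum being over all discs. It is finite and nondecreasing, and $y(1)=1$.

\emph{Growth across a thin slab.} Let $v_0<v_1$ and suppose that $f(v_1,\cdot)-f(v_0,\cdot)\le\delta\le1$. Integrating $\nab_L\Ups=\etab+\zeta'$ from $v_0$ gives
\[
\sup_{[v_0,v_1]}|\Ups|^2\les1+Y(v_0)+\delta Y(v_1).
\]
By \eqref{eq:H2}, \eqref{eq:chibd}, \eqref{eq:om} and \eqref{eq:Xh}, it follows that
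\begin{equation}\label{eq:src}
\int_{v_0}^{v_1}e^u\big(|X|^2+|\zeta|^2+|h|\big)dv\les b^2+Y(v_0)+\delta Y(v_1).
\end{equation}
Jensen's inequality gives $\int_{v_0}^{v_1}e^{u_t}dv\le\delta$ on any disc $D_t$, and H\"older's inequality gives $\fint_{D_t}b^2\les t^{-\ep}$. In the notation of Lemma~\ref{lem:decay}, we conclude that
\[
\int_{v_0}^{v_1}\mathsf Z(t)\,dv\les t^{-\ep}\big(y(v_0)+\delta y(v_1)\big).
\]
By Lemmas~\ref{lem:energy} and~\ref{lem:H1}, Lemma~\ref{lem:decay} applies on every leaf with $M\les1$, and $\int\mathsf E(1)dv\les1$. Apply it with exponent $\ep/2$ and integrate in $v$. Using $\etab=\nab u-\zeta$ and \eqref{eq:src} again, we obtain
\[
y(v_1)\le C_0\big(y(v_0)+\delta y(v_1)\big),\qquad 1\le C_0\les1 .
\]
Fix $\delta=1/(2C_0)$. Then $y(v_1)\le2C_0\,y(v_0)$.

\emph{The number of slabs.} Let $v_0=1$, and define $v_{k+1}>v_k$ by $\max_x(f(v_{k+1},x)-f(v_k,x))=\delta$ for as long as this is possible. Then $y(v_k)\le(2C_0)^k$, and it suffices to bound the number of steps.

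By \eqref{eq:Ypt} and (M2), the $C^{3/4}$ seminorm of $f(v_{k+1},\cdot)-f(v_k,\cdot)$ is $\les(2C_0)^{(k+1)/2}$. So this difference is at least $\delta/2$ on a disc of radius $r_k\simeq(2C_0)^{-k-1}$. By (M1),
\[
\frac\delta2\le\int_{v_k}^{v_{k+1}}\fint_{D_{r_k}}e^u\,dv\les(k+1)\int_{v_k}^{v_{k+1}}\norm{e^{u/2}}_{H^1(S_v)}^2dv .
\]
Divide by $k+1$ and sum. By \eqref{eq:budget}, $\sum_k(k+1)^{-1}\les1$. Since the harmonic series diverges, the number of steps is $\les1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
In view of \eqref{eq:Ypt} and Lemmas~\ref{lem:H1} and~\ref{lem:morrey}, only $|u|\les1$ remains. Use \eqref{eq:ibp2} with a cutoff adapted to $D_r$, $r\le\frac12$. Lemma~\ref{lem:morrey} with $\ep=\frac12$ and $\norm B_{L^2}\les1$ give $\int_{D_r}|\chi|^2|\Ups|^2\les r^{3/4}$ on each leaf. Hence $\int_{D_r}|X|^2\les r^{3/4}$. By (M3), $h$ is the divergence of a bounded field. So (M4) and $\norm u_{H^1}\les1$ bound $u$.
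\end{proof}

\subsection{$L^2$ estimates in terms of $\norm\Ups_{L^\infty}$}\label{sec:L2}
For the rest of this section the foliation is defined on $[1,v_*]$ with $v_*-1\simeq1$. Since $|u|\les1$, integrals in $s$ and in $v$ are comparable. Put
\[
U:=1+\norm\Ups_{L^\infty}.
\]
We write $A_1\lep A_2$ if $A_1\les U^kA_2$ for an \emph{absolute} exponent $k$. All subdivisions below use intervals whose length does not depend on $U$. By \eqref{eq:cmp1}, \eqref{eq:om} and Lemma~\ref{lem:geo}, for $p<\infty$,
\begin{equation}\label{eq:known}
\norm R_{L^2}\les U^3,\qquad \norm\zeta_{L^\infty_xL^2_v}+\norm{(\zeta,\omega)}_{L^4_xL^\infty_v}\les U,\qquad \norm\omega_{L^p_xL^2_v}\les_pU .
\end{equation}
Set
\[
\EE:=1+|R|+|\nab\etab|+(|\chi|+|\zeta|)|\chib|+|\chi|^2+|\zeta|^2+|\etab|^2 .
\]

\begin{lemma}\label{lem:L2}
We have
\[
\norm\EE_{L^2}+\norm{\chib}_{L^2_xL^\infty_v}+\NN_1(\etab)+\norm{\etab}_{L^4_xL^\infty_v}+\norm{\pr_vu}_{L^2_vH^1_x}\lep1 .
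\]
\end{lemma}
\begin{proof}
Since $\norm{\etab}_{L^2(S_v)}\les1$, we have $\norm{\etab}^2_{L^4(S_v)}\les1+\norm{\nab\etab}_{L^2(S_v)}$. Let $I=[v_0,v_1]$. Then
\[
\norm{(1+|\omega|)\etab}_{L^2(I)}\les U\big(1+\norm{\nab\etab}_{L^2(I)}\big)^{1/2}.
\]
Lemma~\ref{lem:hodge}, applied to \eqref{eq:can} and \eqref{eq:gauss}, and the transport equation \eqref{eq:chib} give
\begin{align*}
\norm{\nab\etab}_{L^2(I)}&\les U^3+\norm{\chib}_{L^2_xL^\infty_v(I)},\\
\norm{\chib}_{L^2_xL^\infty_v(I)}&\les U^3+\norm{\chib}_{L^2(S_{v_0})}+|I|^{1/2}\norm{\nab\etab}_{L^2(I)} .
\end{align*}
By subdivision both norms are $\les U^3$. Hence $\norm\EE_{L^2}\lep1$.

Next, \eqref{eq:comm} and \eqref{eq:zeta} give
\begin{equation}\label{eq:Leta}
e^u\nab_L\etab=\nab\pr_vu+O(\EE).
\end{equation}
For a function $\varphi(x)$, equation \eqref{eq:can} says that $\int_{S_v}\etab\cdot\nab\varphi=\int_{S_v}(\rc-\rcb)\varphi$. Differentiate this in $v$, insert \eqref{eq:rho} and \eqref{eq:Leta}, and integrate the term $\Div\beta$ by parts. If $\varphi$ has mean zero on the leaf considered, the term $\pr_v\rcb$ drops out and
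\[
\Big|\int_{S_v}\nab\pr_vu\cdot\nab\varphi\Big|\les\int_{S_v}\EE|\nab\varphi|+\big(1+|\chi|+|\zeta|+|\etab|\big)\EE|\varphi| .
\]
Take $\varphi=\pr_vu-\overline{\pr_vu}$ and use $\norm\varphi_{L^4}\les\norm{\nab\varphi}_{L^2}$. With \eqref{eq:Leta} and Lemma~\ref{lem:sob} we get
\[
\norm{\nab\pr_vu}_{L^2}+\norm{\nab_L\etab}_{L^2}\lep1+\norm{\etab}_{L^4_xL^\infty_v}\lep1+\norm{\nab_L\etab}_{L^2}^{1/2}.
\]
So all these norms are $\lep1$. Finally, differentiating $\int_{S_v}u=0$ gives $|\overline{\pr_vu}|\les1$.
\end{proof}

\subsection{The bound for $\Ups$}\label{sec:Ups}
Write $Y_*=Y(v_*,\cdot)$. By Minkowski's and Sobolev's inequalities, for $p<\infty$,
\begin{equation}\label{eq:Yp}
\norm{\etab}_{L^p_xL^2_v}\lep_p1,\qquad\norm{Y_*}_{L^p}\lep_p1 ,
\end{equation}
with an exponent of $U$ that does not depend on $p$. Define
\[
G(x):=U+B(x)+|\nab\trb|(1,x)+\norm{\EE(\cdot,x)}_{L^2_v},\qquad\text{so that}\qquad\norm G_{L^2}\lep1 .
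\]
Choose $\tilde v$ with $\norm{\bbc}_{L^2(S_{\tilde v})}\les\norm\EE_{L^2}$. Define $\phi,\psi$ by
\[
L\phi=\rho,\qquad L\psi=\sigma,\qquad\phi=\psi=0\ \text{ on }S_{\tilde v}.
\]
Then $|\phi|+|\psi|\les G$.

\begin{lemma}\label{lem:pot}
For $q\in\{q_0,2\}$,
\begin{gather}
|\nab\trb|(v,x)\les\big(1+Y(v,x)\big)G(x),\label{eq:gradtrb}\\
\norm{\nab(\phi,\psi)}_{L^q_xL^2_v}\les\norm G_{L^2}+U\norm{(1+Y_*)^{1/2}G}_{L^q}.\label{eq:gradphi}
\end{gather}
\end{lemma}
\begin{proof}
Multiply \eqref{eq:trb} by $e^u$ and differentiate in $x$. By \eqref{eq:Ypt},
\[
|\pr_v\pr\trb|\les|\pr\trb|+(1+Y)\big(|\nab u|+|\nab\trc|\big)+|\etab|\EE .
\]
Here $|\nab u|\les\EE$, and $\int|\nab\trc|\,dv\les B+U$ by \eqref{eq:cmp3} and \eqref{eq:chibd}. Integration gives \eqref{eq:gradtrb}.

Let $\Xi=\DD_1^\star(\phi,\psi)-\bbc$. By \eqref{eq:comm} and \eqref{eq:bb}, the terms $\DD_1^\star(\rho,\sigma)$ cancel in $\nab_L\Xi$, and
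\[
|\nab_L\Xi|\les|\chi||\nab(\phi,\psi)|+\big(1+|\zeta|+|\etab|\big)\EE .
\]
Let $I$ be an interval with an endpoint $v_0$. Integration from $v_0$ and Lemma~\ref{lem:hodge} give
\begin{align*}
\norm\Xi_{L^q_xL^\infty_v(I)}&\les\norm\Xi_{L^q(S_{v_0})}+\norm{\nab(\phi,\psi)}_{L^q_xL^2_v(I)}+U\norm{(1+Y_*)^{1/2}G}_{L^q},\\
\norm{\nab(\phi,\psi)}_{L^q_xL^2_v(I)}&\les\norm G_{L^q}+|I|^{1/2}\norm\Xi_{L^q_xL^\infty_v(I)} .
\end{align*}
Subdivision, starting from $\tilde v$ in both directions, proves \eqref{eq:gradphi}.
\end{proof}

Let $\mathsf P$ be any of $\phi$, $\psi$ or the frame components $\chib_{AB}$. Then $|\pr_v\mathsf P|\les\EE$ by \eqref{eq:chib}. Since $q_0<2$, H\"older's inequality with \eqref{eq:known}, \eqref{eq:Yp} and Lemma~\ref{lem:pot} bounds $\nab\trb$, $\nab(\phi,\psi)$ and $|\omega||\chib|$ in $L^{q_0}_xL^2_v$. Lemma~\ref{lem:hodge} applied to \eqref{eq:cod} then gives $\norm{\pr\mathsf P}_{L^{q_0}_xL^2_v}\lep1$. In three dimensions $W^{1,12/7}\subset L^4$, and $\sup_v|\mathsf P|^3\les\int|\mathsf P|^2(|\mathsf P|+|\pr_v\mathsf P|)dv$. Therefore
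\begin{equation}\label{eq:P3}
\norm{\mathsf P}_{L^3_xL^\infty_v}\lep1 .
\end{equation}

Set $P_{AB}=\frac12(\chib_{AB}-\phi\,\delta_{AB}-\psi\,\epsilon_{AB})$. In the frame, \eqref{eq:chib} takes the form
\begin{equation}\label{eq:key}
\pr_i(\etab_B)=e^{-u}\theta^A_i\,\pr_vP_{AB}+E_{iB},\qquad |E|\les|\chi||\chib|+\big(|\etab|+|\omega|\big)|\etab| .
\end{equation}
Estimate the first product in $E$ by $L^\infty_xL^2_v\times L^3_xL^\infty_v$ and the second by $L^{12}_xL^2_v\times L^4_xL^\infty_v$. This gives
\begin{equation}\label{eq:E3}
\norm E_{L^3_xL^2_v}\lep1 .
\end{equation}

\begin{lemma}\label{lem:U}
We have $U\les1$.
\end{lemma}
\begin{proof}
Let $W_B=\int_1^v\etab_Be^udv'$. By \eqref{eq:cmp1} and \eqref{eq:H2}, $|\Ups_B-W_B|\les1$. Differentiate $W_B$ in $x$, insert \eqref{eq:key} and integrate by parts in $v$. Since $|\pr_v\theta|\les|\chi|$,
\[
|\pr W|\les\sup_v|P|+\int\big(|E|+|\etab||\nab u|\big)dv\les\sup_v|P|+\norm E_{L^2_v}+U(1+Y_*).
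\]
By \eqref{eq:Yp}, \eqref{eq:P3} and \eqref{eq:E3}, there is an absolute $k\ge1$ with $\norm{\pr W(v,\cdot)}_{L^3}\les U^k$. Hence the $C^{1/3}$ seminorm of $W(v,\cdot)$ is $\les U^k$.

On the other hand $|W|^2\les Y$, so Lemma~\ref{lem:morrey} gives $\fint_{D_r}|W|\les_\ep r^{-\ep/2}$. For all $r\le1$ we conclude that
\[
U\les_\ep r^{-\ep/2}+U^kr^{1/3}.
\]
Choose $\ep=1/(3k)$ and $r=U^{-3k}$. Then $U\les U^{1/2}$.
\end{proof}

\subsection{The bound for $\trb$ and the remaining norms}\label{sec:trace}
From now on $\lep$ is the same as $\les$. Let $\YY(v)=1+\norm{Y(v)}_{L^\infty(S)}$.

\begin{lemma}\label{lem:Y}
We have $\YY(v_*)\les1$.
\end{lemma}
\begin{proof}
By \eqref{eq:known} and \eqref{eq:P3}, $\norm{(1+|\omega|)\chib}_{L^2}\les1$. So Lemmas~\ref{lem:pot} and~\ref{lem:hodge} with $q=2$ give
\begin{equation}\label{eq:dP}
\norm{(\nab\chib,\pr P)}_{L^2([1,v])}^2\les\YY(v_*)+\int_1^v\YY^2dv' .
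\end{equation}
Apply Lemma~\ref{lem:trace} to \eqref{eq:key}, with $F=\etab_B$, $a=e^{-u}\theta$, $I=[1,v]$ and $J=[1,v_*]$. By Lemma~\ref{lem:L2} and \eqref{eq:E3}, the norms $\norm F_{H^1}$, $\norm{\pr_vP}_{L^2}$ and $\norm E_{L^3_xL^2_v}$ are $\les1$. Next, $|\pr_va|\les|\pr_vu|+|\chi|$ is bounded in $L^2_vL^4_x$, so $\norm{F\pr_va}_{L^2}\les1$. Finally $|\pr a|\les|\pr\theta|+|\nab u|$ is bounded in $L^2_xL^\infty_v$, by Lemmas~\ref{lem:geo} and~\ref{lem:L2}. So $\norm{F\pr a}_{L^2}\les\YY(v_*)^{1/2}$. Squaring the resulting estimate, we find
\[
\YY(v)^2\les\YY(v_*)+\int_1^v\YY^2dv' .
\]
Gr\"onwall's lemma gives $\YY(v_*)^2\les\YY(v_*)$.
\end{proof}

We can now complete Step 3. The flux is bounded by \eqref{eq:known}. Lemma~\ref{lem:Y} bounds $\etab$, and hence $\nab u$, in $L^\infty_xL^2_v$. It bounds $\trb$ in $L^\infty$ by \eqref{eq:Ypt}, and $\nab\trb$ in $L^2_xL^\infty_v$ by \eqref{eq:gradtrb}. It bounds $\NN_1(\chib)$ by \eqref{eq:dP} and \eqref{eq:chib}.

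By \eqref{eq:cmp3} and Lemma~\ref{lem:geo}, $\nab\trc$ is bounded in $L^2_xL^\infty_v$, and $\nab\chi,\nab\zeta'$ are bounded in $L^2$. By \eqref{eq:cmp2}, $\nab\Ups$ is bounded in $L^2_xL^\infty_v$. Therefore $\zeta=\zeta'+\chi\cdot\Ups$ and $\nab u=\etab+\zeta$ have bounded $\NN_1$ norms, where \eqref{eq:zeta} is used for $\nab_L\zeta$. The norm of $L\log\Omega$ is covered by Lemma~\ref{lem:L2}.

Each term of the integrand in \eqref{eq:n} is now the product of a factor bounded in $L^\infty_xL^2_v$ and a factor bounded in $L^2$. So $n$, and with it $\mu$, is bounded in $L^2_xL^\infty_v$. This proves $\mathcal O\les1$.

\section{Local existence and higher regularity}\label{sec:exist}

This section carries out Step 2. Constants here may depend on smooth norms of $\HH$. Extend the geodesic quantities smoothly to a slightly larger range of $s$.

For a graph $s=f(x)$, the form $\omega-\omega|_S$ does not depend on the parallel frame, so it is globally defined. By \eqref{eq:om} it is affine in $df$. By \eqref{eq:cmp2}, $\trc\,\trb$ equals $2\Div(\trc\,\Ups)$ plus a polynomial in $df$. Therefore \eqref{eq:can} has the form
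\[
\Delta u=\Div\mathsf X(x,f,df)+\mathsf h(x,f,df)-\overline{\mathsf h},\qquad\overline u=0 ,
\]
where the operators belong to the metric $g(f(x),x)$. Here $\mathsf X$ and $\mathsf h$ are smooth, and $\mathsf X$ is affine in $df$. By Schauder theory in divergence form \cite[Chapter 8]{GT}, the solution $u[f]$ is a smooth map from an open subset of $C^{k,1/2}(S)$ to $C^{k,1/2}(S)$, for each $k\ge1$. It is bounded on bounded sets. For $k\ge2$ the same estimates give
\begin{equation}\label{eq:tame}
\norm{e^{u[f]}}_{C^{k,1/2}}\le C_k\big(\norm f_{C^{k-1,1/2}}\big)\big(1+\norm f_{C^{k,1/2}}\big).
\end{equation}

Canonical foliations are the solutions of the ordinary differential equation
\[
\pr_vf=e^{u[f]},\qquad f(1,\cdot)=1 .
\]
The Picard--Lindel\"of theorem gives a unique local solution in every $C^{k,1/2}$. By \eqref{eq:tame} and Gr\"onwall's lemma, the solution is smooth and can be continued for as long as $f\le s_*$ and $\norm f_{C^{1,1/2}}$ stays bounded.

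While $f\le s_*$, Proposition~\ref{prop:apriori} applies. By (M2), $f$ is bounded in $C^{3/4}$, and so is the metric $g(f(x),x)$. By \eqref{eq:cmp2},
\[
2\Delta f=\trb+O(1+|\Ups|^2).
\]
By (M3), in each chart this is an equation $\pr_i(A^{ij}\pr_jf)=\pr_iH^i$ with $H$ bounded in $C^{1/2}$. The Schauder estimate \cite[Theorem 8.32]{GT} bounds $f$ in $C^{1,1/2}$. Since $v$ also stays bounded, the solution continues smoothly up to a finite $v_*$ at which $\max f=s_*$. This finishes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:schw}}\label{sec:schw}

Write the leaves as $r=e^{w(v,\cdot)}$ over the unit sphere $(\mathbb S^2,\mathring g)$. Then $g=e^{2w}\mathring g$, $\zeta=\nab w$ and $\rc=-2me^{-3w}$. With $V=u-w$ we have $\pr_vw=e^V$ and $\etab=\nab V$. So \eqref{eq:can} gives
\[
\mathring\Delta V=2m\Big(e^{-w}-e^{2w}\frac{\int e^{-w}}{\int e^{2w}}\Big).
\]
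We take axisymmetric data, so that $w$ is axisymmetric by uniqueness. In the variable $y=1-\cos\vartheta\in[0,2]$ the equation integrates to
\begin{equation}\label{eq:Vy}
-y(2-y)\pr_yV=J\,(p_+-p_-),
\end{equation}
where
\[
J=2m\int_0^2e^{-w}dy,\qquad p_+(y)=\frac{\int_0^ye^{2w}}{\int_0^2e^{2w}},\qquad p_-(y)=\frac{\int_0^ye^{-w}}{\int_0^2e^{-w}} .
\]
Define the median $\ell(v)$ by $p_+(\ell)=\frac12$, and put $\tau(v)=w(v,\frac12)$ and $\gamma=3/(32e)$. Choose a smooth $w(1,\cdot)>\log3m$ such that
\[
\pr_yw(1,\cdot)<0,\qquad\tau(1)=\log4m,\qquad\ell(1)\le\tfrac14,\qquad4\gamma^{-2}(2\ell(1))^\gamma<1 .
\]
The last two conditions are met by adding a tall bump near $y=0$.

While $\pr_yw<0$, the function $p_+$ is concave and $p_+\ge y/2\ge p_-$. Then $\pr_yV\le0$, and so $\pr_v\pr_yw\le0$. Hence $\pr_yw<0$ for all $v$.

Suppose that $\ell<\frac12$ and $\tau\le\tau(1)+1$. Then $J\ge3me^{-\tau}\ge8\gamma$. On $[\ell,\frac12]$ we have $p_+-p_-\ge\frac14$. On $[0,\ell]$, concavity gives $p_+-p_-\ge y/(4\ell)$. So \eqref{eq:Vy} yields
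\[
e^{V(\ell)}\ge(2\ell)^{-\gamma}\,\dot\tau,\qquad V(y)\ge V(\ell)+\gamma/2\quad\text{for }y\le\ell/2 .
\]
Since $V$ is nonincreasing and $p_+(\ell/2)\ge\frac14$,
\[
(\pr_vp_+)(\ell)=\int_0^\ell\big(e^V-e^{V(\ell)}\big)dp_++\int_\ell^2\big(e^{V(\ell)}-e^V\big)dp_+\ge\frac\gamma8e^{V(\ell)} .
\]
By concavity, $\pr_yp_+(\ell)\le1/(2\ell)$. Differentiating $p_+(\ell)=\frac12$, we get
\[
\dot\ell\le-\frac\gamma4\,\ell\,(2\ell)^{-\gamma}\dot\tau,\qquad\text{that is,}\qquad\frac d{dv}(2\ell)^\gamma\le-\frac{\gamma^2}4\dot\tau .
\]
Thus $\ell$ decreases and $\tau-\tau(1)\le4\gamma^{-2}(2\ell(1))^\gamma<1$. By continuity the two assumptions hold for as long as the foliation exists. Hence $r\le4em<11m$ on every leaf wherever $y\ge\frac12$, that is, wherever $\vartheta\ge\pi/3$.

On the other hand, Theorem~\ref{thm:main} applies for every $s_*$, so $r$ is unbounded on the union of the leaves. On each leaf it is largest at $\vartheta=0$. \qed

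\appendix
\section{Proof of Lemmas~\ref{lem:decay} and~\ref{lem:trace}}\label{app}

\subsection{Proof of Lemma~\ref{lem:decay}}
Here $\les$ depends only on $M$. Put
\[
\Phi(r)=\Big(\fint_{D_r}|\pr u|^{4/3}\Big)^{3/2},\qquad\widetilde{\mathsf E}(r)=e^{-u_r}\mathsf E(r),\qquad\widetilde{\mathsf Z}(r)=e^{-u_r}\mathsf Z(r).
\]
H\"older's inequality and (M1) give, for any $F$,
\begin{equation}\label{eq:A1}
\Big(\fint_{D_r}|F|^{3/2}\Big)^{4/3}\les e^{-u_r}\fint_{D_r}e^u|F|^2 .
\end{equation}

\emph{A Caccioppoli inequality.} Let $c=u_{2r}$, and let $\varphi$ be a cutoff between $D_r$ and $D_{2r}$. Testing the equation with $\varphi^2(e^u-e^c)$ and using Young's inequality, we get
\[
\mathsf E(r)\les\mathsf Z(2r)+r^{-2}\fint_{D_{2r}}e^{-u}(e^u-e^c)^2 .
\]
The last integrand is at most $e^c|u-c|^2e^{|u-c|}$. By Cauchy--Schwarz, (M1) and the Sobolev--Poincar\'e inequality $W^{1,4/3}\subset L^4$,
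\begin{equation}\label{eq:A2}
\widetilde{\mathsf E}(r)\les\Phi(2r)+\widetilde{\mathsf Z}(2r).
\end{equation}

\emph{Freezing the coefficients.} Let $A_r$ be the mean of $A$ on $D_r$, and let
\[
d(r)=\Big(\fint_{D_r}|A-A_r|^{12}\Big)^{1/12}\les r\Big(\fint_{D_r}|\pr A|^{12/7}\Big)^{7/12}.
\]
With $c_t=\norm{\pr A}_{L^2(D_t\setminus D_{t/2})}$ and $r,t$ dyadic, H\"older's inequality gives $d(r)^{12/7}\les\sum_{t\le r}(t/r)^{2/7}c_t^{12/7}$. By Young's convolution inequality, $\sum_rd(r)^2\les\sum_tc_t^2\les1$.

Let $w$ be the potential, for the operator $\pr_i(A_r^{ij}\pr_j\,\cdot)$, of
\[
\Div\big(\mathbf 1_{D_r}((A_r-A)\pr u+X)\big)+\mathbf 1_{D_r}h .
\]
Use the Calder\'on--Zygmund estimate for the first term and the bound $C/|x|$ on the gradient of the fundamental solution for the second. With \eqref{eq:A1} and $\norm h_{L^1}\le M$ we get
\[
\Big(\fint_{D_r}|\pr w|^{4/3}\Big)^{3/2}\les d(r)^2\widetilde{\mathsf E}(r)+\widetilde{\mathsf Z}(r)+r^2\Big(\fint_{D_r}|h|\Big)^2\les d(r)^2\widetilde{\mathsf E}(r)+\widetilde{\mathsf Z}(r).
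\]
The function $u-w$ solves a homogeneous equation with constant coefficients on $D_r$. The interior gradient estimate therefore gives, for $\tau\le\frac14$,
\[
\Phi(2\tau r)\les\Phi(r)+\tau^{-3}\big(d(r)^2\widetilde{\mathsf E}(r)+\widetilde{\mathsf Z}(r)\big).
\]
Combining this with \eqref{eq:A1} and \eqref{eq:A2}, we arrive at
\[
\widetilde{\mathsf E}(\tau r)\le C_1\big(1+\tau^{-3}d(r)^2\big)\widetilde{\mathsf E}(r)+C(M,\tau)\widetilde{\mathsf Z}(r),
\]
where $C_1$ does not depend on $\tau$.

\emph{Iteration.} Fix a dyadic $\tau$ with $C_1\le\tau^{-\ep/2}$. The product $\prod_j(1+\tau^{-3}d(\tau^j)^2)$ is bounded in terms of $M$ and $\tau$. Hence
\[
\widetilde{\mathsf E}(\tau^j)\les_\ep\tau^{-j\ep/2}\widetilde{\mathsf E}(1)+\sum_{i<j}\tau^{-(j-i)\ep/2}\widetilde{\mathsf Z}(\tau^i).
\]
By (M1), $e^{u_r-u_t}\les_\ep(t/r)^{\ep/2}$ for $r\le t$. This proves the lemma for $r=\tau^j$. For $\tau^{j+1}<r\le\tau^j$, use $\mathsf E(r)\le\tau^{-2}\mathsf E(\tau^j)$. \qed

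\subsection{Proof of Lemma~\ref{lem:trace}}
Let $r=|x-x_0|$, and let $d$ be the distance from $(v,x)$ to the two points of $\pr I\times\{x_0\}$. Hardy's inequality in three dimensions gives $\norm{F/d}_{L^2}\les\norm F_{H^1}$.

Let $\varphi(r)$ be a cutoff equal to $1$ for $r\le\frac12$ and to $0$ for $r\ge1$. For $v\in I$ set
\[
\kappa(v,x)=\varphi(r)\min\big(1,\operatorname{dist}(v,\pr I)/r\big).
\]
Then $\kappa=0$ on $\pr I$, and $|\pr_v\kappa|+|\pr\kappa|\les1+d^{-1}$. Moreover $|\pr\kappa|/r\les1+d^{-2}$, because $d\le\sqrt2\,r$ wherever the minimum is less than $1$.

The function $Q(x)=\int_I\kappa F^2dv$ tends to $\int_IF(v,x_0)^2dv$ as $x\to x_0$. In polar coordinates, this limit is at most $\frac1{2\pi}\int|\pr Q|\,r^{-1}dx$. We have
\[
\pr_iQ=\int_I(\pr_i\kappa)F^2dv+2\int_I\kappa FE_i\,dv+2\Gamma_i,\qquad\Gamma_i=\int_I\kappa Fa_i^A\,\pr_vP_A\,dv .
\]
The first term contributes $\les\norm F_{H^1}^2$, by Hardy's inequality. The second has $L^{12/5}$ norm $\les\norm F_{L^{12}_xL^2_v}\norm E_{L^3_xL^2_v}$. Since $r^{-1}\in L^{12/7}$ locally, it contributes $\les\norm F_{H^1}\norm E_{L^3_xL^2_v}$.

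For the third term, integration by parts in $r$ gives $\int|\Gamma|\,r^{-1}dx\le\int|\pr\Gamma|\,dx$. Integrating by parts in $v$, with no boundary terms, we find
\[
\pr_j\Gamma_i=\int_I\Big(\pr_j(\kappa Fa_i^A)\,\pr_vP_A-\pr_v(\kappa Fa_i^A)\,\pr_jP_A\Big)dv .
\]
Cauchy--Schwarz and Hardy's inequality bound the $L^1$ norm of this expression by the last two terms in the statement. \qed

\end{document}
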